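\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sch}{Sch}
\DeclareMathOperator{\re}{Re}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{pred}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}

\begin{document}

\title[Signatures of the Ricci operator]{Possible signatures of the Ricci operator\\ on smooth manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a signature with at least one negative and at least two nonzero eigenvalues. We prove that a closed manifold of dimension at least three has a Riemannian metric whose Ricci operator has this signature everywhere if and only if its tangent bundle splits accordingly. For nondegenerate indefinite signatures we also determine the weak homotopy type of the space of such metrics, on any manifold of dimension at least three and for metrics invariant under a free proper action of cohomogeneity at least three.

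\vspace{2mm}\noindent Key words and phrases: Ricci operator, signature of the Ricci curvature, invariant Riemannian metrics, $h$-principle, convex integration.
\end{abstract}

\maketitle

\section*{Introduction and the main results}

It is a classical problem to find which signs the eigenvalues of the Ricci operator can take on a given space (see the introduction of \cite{AL}). We say that a symmetric operator has {\it signature $(p,q,z)$} if it has $p$ positive, $q$ negative and $z$ zero eigenvalues. A Riemannian metric has {\it Ricci signature $(p,q,z)$} if its Ricci operator has this signature at every point.

Most of the work on this problem concerns left-invariant metrics on Lie groups. It was solved by J.~Milnor \cite{Mi} in dimension $3$, by A.G.~Kremlyov and Yu.G.~Nikonorov \cite{KN} in dimension $4$, and by R.M.~Arroyo and R.A.~Lafuente \cite{AL} for nilpotent groups. The answers contain many gaps. For instance, $(2,1,0)$ and $(1,1,1)$ do not occur on three-dimensional groups. On an $n$-dimensional solvable group, Nikonorov \cite{Nik} proved that the signature is $(0,0,n)$, or is $(0,1,n-1)$, or has $q\geq 2$.

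For arbitrary metrics, the two extreme cases are well studied. The condition $q=0$ restricts the topology of a closed manifold, by the theorems of Myers and of Cheeger and Gromoll \cite{CG}. In contrast, J.~Lohkamp \cite{Lo} proved that every manifold of dimension $n\geq3$ has a complete metric of negative Ricci curvature; closed three-manifolds had been treated by L.Z.~Gao and S.-T.~Yau \cite{GY}. For the remaining signatures, the literature contains examples and conditional obstructions. Thus A.B.~Aazami and C.M.~Melby-Thompson \cite{AM} excluded Milnor's two missing signatures on closed three-manifolds under additional assumptions on the eigenvalues and eigenvectors.

In this paper we ask {\it which Ricci signatures occur on a given manifold when the metric need not be homogeneous}. Our answer is the following

\begin{theorem}\label{main}
Let $M$ be a closed manifold of dimension $n=p+q+z\geq 3$, where $q\geq 1$ and $p+q\geq 2$. Then the following assertions are equivalent:
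\begin{enumerate}
\item $M$ has a smooth Riemannian metric of Ricci signature $(p,q,z)$;
\item $TM$ is a direct sum of subbundles of ranks $p$, $q$ and $z$.
\end{enumerate}
Moreover, every symmetric $2$-tensor field of signature $(p,q,z)$ is homotopic, through such fields, to the Ricci tensor of a metric. This metric can be taken arbitrarily $C^1$-close to $g_0$, with scalar curvature arbitrarily $C^0$-close to that of $g_0$. Here $g_0$ is any given metric if $p\geq1$, and any given metric of negative Ricci curvature if $p=0$.
\end{theorem}

\begin{remark}
The case $p=z=0$ is Lohkamp's theorem, which we use when $p=0$ and only then. For $q=0$ and $p\geq1$ the equivalence is false, as the torus shows. Apart from those with $q=0$, the only signature not covered is $(0,1,n-1)$, the exceptional signature of \cite{Nik}. We leave it open.
\end{remark}

For nondegenerate indefinite signatures we can allow noncompact manifolds, families of metrics, and symmetries. Let a Lie group $G$, possibly trivial, act freely and properly on a manifold $M$. Denote by $\mathcal R^G_{p,q}$ the space of $G$-invariant metrics of Ricci signature $(p,q,0)$, and by $\mathcal T^G_{p,q}$ the space of $G$-invariant symmetric $2$-tensor fields of signature $(p,q,0)$. Both carry the topology of $C^\infty$-convergence on compact sets.

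\begin{theorem}\label{hprin}
Let $p,q\geq1$, $p+q=\dim M$ and $\dim (M/G)\geq3$. Then the map
$$
\Ric:\mathcal R^G_{p,q}\longrightarrow \mathcal T^G_{p,q}
$$
is a weak homotopy equivalence. If $\mathcal T^G_{p,q}\neq\emptyset$, then for every invariant metric $g$ and every continuous function $\eps>0$ on $M/G$ there is $g'\in\mathcal R^G_{p,q}$ with $|g'-g|+|\nabla(g'-g)|<\eps$. In particular, if $g$ is complete, then $g'$ can be taken complete.
\end{theorem}

For open manifolds and trivial $G$, the first assertion also follows from Gromov's $h$-principle for open invariant relations \cite{Gr}. That principle gives no complete metrics and does not apply to closed manifolds.

We list three consequences.

\begin{cor}\label{c1}
A closed connected manifold of dimension $n\geq3$ has a metric of Ricci signature $(n-1,1,0)$ if and only if its Euler characteristic is zero. Every finitely presented group is the fundamental group of such a manifold.
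\end{cor}

Closed manifolds with $n-1$ positive Ricci eigenvalues are discussed in the preprint \cite{Wo} with a view to restricting their fundamental groups. By Corollary~\ref{c1}, this sign condition alone gives no restriction. We say nothing about the stronger condition that the two smallest eigenvalues have positive sum.

\begin{cor}\label{c2}
Every closed orientable three-manifold has metrics of Ricci signatures $(2,1,0)$, $(1,1,1)$, $(1,2,0)$ and $(0,2,1)$.
\end{cor}

\begin{cor}\label{c3}
Let $G$ be a simply connected solvable Lie group of dimension $n\geq3$.
\begin{enumerate}
\item A compact quotient of $G$ by a discrete subgroup has metrics of all Ricci signatures with $q\geq1$ and $p+q\geq2$. A metric of any other constant Ricci signature on it is flat or has Ricci signature $(0,1,n-1)$.
\item $G\times T^3$ has a complete $G$-invariant metric of Ricci signature $(n+2,1,0)$.
\end{enumerate}
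\end{cor}

Hence the second negative eigenvalue found in \cite{Nik} is forced by homogeneity, and not by the topology.

Our method is convex integration in the sense of Nash \cite{Na} and Gromov \cite{Gr}. The waves we use are analogous to those of De Lellis and Sz\'ekelyhidi \cite{DS} for the Euler equations, and the absorption of errors into the amplitudes in Section~3 is an idea of K\"all\'en \cite{Ka}. Convex integration was applied to the scalar curvature by Aliouane, Rifford and Theilli\`ere \cite{ART}. Schur complements are used to read off Ricci signatures in \cite{Nik,AL}.

The paper has four sections. In the first we show how a $C^1$-small change of the metric can rotate the eigenvectors of the Ricci operator. In the second we use this to bring the Ricci operator arbitrarily close to an operator of the required signature. The third section makes the zero eigenvalues exactly zero, by an iteration that converges in $C^\infty$. The last section contains the proofs of the theorems and corollaries.

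\section{Notations and auxiliary results}

We use a background metric $g$, with connection $\nabla$, to identify vectors with covectors and symmetric $2$-tensors with symmetric operators. In particular, the Ricci tensor $\Ric(g')$ of another metric is regarded as a $g$-symmetric operator. By the law of inertia, it has the same signature as the Ricci operator of $g'$. We write $|\cdot|$ for the operator norm of operators and for the usual norm of other tensors, and we put
$$
\|h\|_j=\sum_{i\leq j}\sup|\nabla^ih|,\quad Jh=(h,\nabla h,\nabla^2h),\quad |Jh|=|h|+|\nabla h|+|\nabla^2h|.
$$

The connections of $g+h$ and $g$ differ by $\Xi^k_{ij}=\frac12(g+h)^{kl}(\nabla_ih_{jl}+\nabla_jh_{il}-\nabla_lh_{ij})$, and
$$
\Ric(g+h)_{ij}-\Ric(g)_{ij}=\nabla_k\Xi^k_{ij}-\nabla_i\Xi^k_{kj}+\Xi^k_{kl}\Xi^l_{ij}-\Xi^k_{il}\Xi^l_{kj}.
$$
Therefore
\begin{equation}\label{E}
\Ric(g+h)=\Ric(g)+\mathcal E(Jh),
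\end{equation}
where $\mathcal E$ is a smooth $O(n)$-equivariant function with values in symmetric operators. It is defined for $|h|<1$ and depends only on $n$. For $|h|\leq1/2$ we have
\begin{equation}\label{lin}
|\mathcal E(Jh)-Ph|\leq C(n)\bigl(|h|\,|\nabla^2h|+|\nabla h|^2\bigr),
\end{equation}
where
$$
(Ph)_{ij}=\tfrac12\bigl(\nabla^k\nabla_ih_{jk}+\nabla^k\nabla_jh_{ik}-\nabla^k\nabla_kh_{ij}-\nabla_i\nabla_j\trace h\bigr).
$$
The map $\mathcal E(0,0,\cdot)$ is linear, and it sends $\xi\otimes\xi\otimes H$ to the symbol of $P$,
\begin{equation}\label{symb}
\sigma_\xi(H)=\tfrac12\bigl(\xi\otimes H\xi+H\xi\otimes\xi-|\xi|^2H-(\trace H)\,\xi\otimes\xi\bigr).
\end{equation}

Every open cover of a $d$-dimensional manifold has a locally finite refinement $\{\Omega_j\}$ such that each point lies in at most $d+1$ of the sets $\Omega_j$. There are then smooth functions $\chi_j\geq0$ with $\supp\chi_j\subset\Omega_j$ and $\sum_j\chi_j^2=1$. We call $\{\Omega_j,\chi_j\}$ a {\it standard refinement}.

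\smallskip

{\it In Sections 1 and 2, the group $G$ acts freely and properly on $M$, $\dim M=n$ and $\dim(M/G)\geq3$.} Let $D^k$ be the closed $k$-ball and $X=(M/G)\times D^k$. A {\it field} is a smooth $G$-invariant tensor field on $M$ that depends on $t\in D^k$, continuously together with all its derivatives. The metric $g$ and all functions are fields in this sense. We regard fields as sections of vector bundles over $X$, so supports and suprema are taken in $X$. We never differentiate in $t$. For Theorem~\ref{main} it is enough to take $G$ trivial and $k=0$.

\begin{lem}\label{wave}
Let $T$ be a trace-free symmetric field with compact support. Let $\psi$ be a function defined near $\supp T$ such that $\nabla\psi\neq0$ and $|T\nabla\psi|\leq\kappa|\nabla\psi|$. Put $h=2\lambda^{-2}|\nabla\psi|^{-2}\cos(\lambda\psi)\,T$. Then, uniformly as $\lambda\to\infty$,
$$
\|h\|_1\to0,\qquad |\nabla^2h|\leq C(n)|T|+o(1),\qquad |Ph-\cos(\lambda\psi)T|\leq2\kappa+o(1).
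$$
\end{lem}

\begin{proof}
Let $\xi=\nabla\psi/|\nabla\psi|$. We have $\|h\|_1=O(\lambda^{-1})$ and $\nabla^2h=-2\cos(\lambda\psi)\,\xi\otimes\xi\otimes T+O(\lambda^{-1})$. By (\ref{symb}), $-2\sigma_\xi(T)=T-\xi\otimes T\xi-T\xi\otimes\xi$.
\end{proof}

\begin{lem}\label{rot}
Let $e,f$ be orthonormal vector fields on an open set $\Omega\subset X$, and let $\alpha\geq0$ be a function with compact support in $\Omega$. Put $S=e\otimes e-f\otimes f$, and let $R_\theta$ be the rotation by the angle $\theta$ in the plane of $e,f$. For every $\eps>0$ there are a function $\theta$ and a symmetric field $h$, both supported in $\supp\alpha$, such that
\begin{gather*}
|\theta|\leq C\alpha,\qquad \|h\|_1\leq\eps,\qquad|\nabla^2h|\leq C(\alpha+\alpha^2)+\eps,\\
\bigl|Ph-(R_\theta SR_\theta^{-1}-S+\alpha^2S)\bigr|\leq C\alpha^3+\eps,
\end{gather*}
where $C$ depends only on $n$ and $k$.
\end{lem}

\begin{proof}
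Fix $\kappa>0$. Since $\dim(M/G)\geq3$, at every point of $\Omega$ some nonzero covector of $M/G$ annihilates $e$ and $f$. Hence near this point there is a function $\varphi$ with $1\leq|\nabla\varphi|\leq2$ and $|d\varphi(e)|,|d\varphi(f)|\leq\kappa$. Take a standard refinement of the cover of $X$ by these neighborhoods and by $X\setminus\supp\alpha$. Let $\Omega_1,\dots,\Omega_L$ be its members that meet $\supp\alpha$, with corresponding functions $\varphi_j$. Put
$$
\psi_j=10^j\varphi_j,\qquad \theta=\alpha\sum_j\chi_j\cos(\lambda\psi_j),\qquad S'=e\otimes f+f\otimes e.
$$
Then $|\theta|\leq C\alpha$. Since $R_\theta SR_\theta^{-1}=\cos(2\theta)S+\sin(2\theta)S'$, the field $R_\theta SR_\theta^{-1}-S+\alpha^2S$ differs by at most $C\alpha^3$ from
\begin{equation}\label{sumw}
2\theta S'-(2\theta^2-\alpha^2)S.
\end{equation}
Further,
$$
2\theta^2-\alpha^2=\alpha^2\sum_j\chi_j^2\cos(2\lambda\psi_j)+2\alpha^2\sum_{j>l}\sum_{\pm}\chi_j\chi_l\cos\bigl(\lambda(\psi_j\pm\psi_l)\bigr).
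$$
So (\ref{sumw}) is a finite sum of terms $\cos(\lambda\psi)T$, where $T$ is a multiple of $S$ or $S'$ and $|T|\leq C(\alpha+\alpha^2)$. Each point lies in the supports of at most $C$ of these $T$. For $j>l$ we have $|\nabla(\psi_j\pm\psi_l)|\geq\frac45\,10^j$ on $\Omega_j\cap\Omega_l$. Hence every term satisfies $\nabla\psi\neq0$ and $|T\nabla\psi|\leq C\kappa|T|\,|\nabla\psi|$. Apply Lemma~\ref{wave} to each term and add the results. It remains to choose first $\kappa$ small and then $\lambda$ large.
\end{proof}

\begin{lem}\label{stage}
Let $0<\gamma\leq\Gamma$, let $F,Y$ be symmetric fields, and let $\beta\geq0$ be a function with compact support. Suppose that $Y=0$ wherever $\beta=0$. Suppose also that at each point where $\beta>0$ there are an orthonormal eigenbasis $\{e_a\}$ of $F$, with eigenvalues $r_a\in[-\Gamma,\Gamma]$, and numbers $c_{ab}\in[0,\Gamma]$ such that
\begin{equation}\label{cone}
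Y=\sum_{a,b}c_{ab}(e_a\otimes e_a-e_b\otimes e_b),\qquad c_{ab}=0\ \text{ unless }\ r_a-r_b\geq\gamma .
\end{equation}
Then for all $\delta,\eps\in(0,1]$ there are a field $U$ of orthogonal operators and a symmetric field $h$ with
\begin{gather*}
|U-I|\leq C\delta^{1/2},\qquad\|h\|_1\leq\eps,\qquad\|h\|_2\leq C,\\
\bigl|Ph-(UFU^{-1}-F+\delta Y)\bigr|\leq C\delta^{3/2},
\end{gather*}
where $C$ depends only on $n,k,\gamma,\Gamma$. The field $U$ is joined to $I$ by a path of fields of orthogonal operators. Outside a compact subset of $\{\beta>0\}$, this path is constant and $h=0$.
\end{lem}

\begin{proof}
Given a point where $\beta>0$, extend its basis $\{e_a\}$ to an orthonormal frame on a neighborhood contained in $\{\beta>0\}$, and keep $r_a$ and $c_{ab}$ constant. Shrink the neighborhood until $|F-\sum r_ae_a\otimes e_a|\leq\delta^{3/2}$ and the equality in (\ref{cone}) holds up to an error $\delta^{1/2}$. Given a point where $\beta=0$, take a neighborhood on which $|Y|\leq\delta^{1/2}$, and put $c_{ab}=0$. Choose a standard refinement. Each $\Omega_j$ inherits the data of one neighborhood containing it.

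There are finitely many triples $(j,a,b)$ such that $c_{ab}>0$ on $\Omega_j$. Number them by $l=1,\dots,L$, and put
$$
\gamma_l=\tfrac12(r_a-r_b),\qquad\alpha_l=\chi_j(\delta c_{ab}/\gamma_l)^{1/2},\qquad S_l=e_a\otimes e_a-e_b\otimes e_b.
$$
Then $\alpha_l\leq C\delta^{1/2}$, each point lies in at most $C$ of the sets $\supp\alpha_l$, and
\begin{equation}\label{Ysum}
\Bigl|\sum_l\gamma_l\alpha_l^2S_l-\delta Y\Bigr|\leq\delta^{3/2}.
\end{equation}

Put $U_0=I$. Given $U_{l-1}$, apply Lemma~\ref{rot} to the vector fields $U_{l-1}e_a$, $U_{l-1}e_b$ and the function $\alpha_l$, with $\min(\delta^{3/2},\eps/(L\Gamma))$ in place of $\eps$. We obtain a rotation $R_l$ and a field $h_l$. Put $U_l=R_lU_{l-1}$ and $F_l=U_lFU_l^{-1}$. At each point at most $C$ of the $R_l$ differ from $I$, so $|U_l-I|\leq C\delta^{1/2}$ for all $l$.

Let $\widetilde S_l=U_{l-1}S_lU_{l-1}^{-1}$. On $\supp\alpha_l$, the operator $F_{l-1}$ is, up to an error $\delta^{3/2}$, the sum of $\gamma_l\widetilde S_l$ and an operator that commutes with $R_l$. Also $|\widetilde S_l-S_l|\leq C\delta^{1/2}$. Thus Lemma~\ref{rot} gives
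$$
\bigl|\gamma_lPh_l-(F_l-F_{l-1}+\gamma_l\alpha_l^2S_l)\bigr|\leq C\delta^{3/2},
$$
and the left side vanishes outside $\supp\alpha_l$. Summing over $l$ and using (\ref{Ysum}), we get the required estimates for $U=U_L$ and $h=\sum\gamma_lh_l$. The path is obtained by multiplying the angles of all the $R_l$ by a number in $[0,1]$, without changing their planes.
\end{proof}

\section{Deformations of the Ricci operator}

Suppose that $\Ric(g)=F+B$, where $F$ has the required signature. The next proposition removes the term $B$, up to a small error, at the cost of a homotopy of $F$.

\begin{pred}\label{absorb}
Let $F$ be a symmetric field of constant signature $(p,q,z)$ with $q\geq1$. Let $B$ be a symmetric field and $\beta$ a function with compact support such that $|B|\leq\beta\leq\Gamma$. If $p=0$, assume that $B\leq0$. Suppose that on $\supp\beta$ the nonzero eigenvalues of $F$ have absolute values in $[\gamma,\Gamma]$, $\gamma>0$. Then for every $\eps>0$ there are symmetric fields $F'$ and $h$ with the following properties.
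\begin{enumerate}
\item $F'$ is joined to $F$ by a path of fields of signature $(p,q,z)$ that is constant on $\{\beta=0\}$, and $h=0$ outside a compact subset of $\{\beta>0\}$.
\item On $\supp\beta$ the nonzero eigenvalues of $F'$ have absolute values in $[\gamma,C_0\Gamma]$, where $C_0$ depends only on $n$. Moreover, $\trace F'=\trace(F+B)$.
\item $\|h\|_1\leq\eps$ and $\bigl|\Ric(g+h)-\Ric(g)-(F'-F-B)\bigr|\leq\eps$.
\end{enumerate}
\end{pred}

\begin{proof}
Fix an integer $N$ and put $\delta=1/N$. We construct fields $F_0=F,F_1,\dots,F_N$ of signature $(p,q,z)$. Below, $C$ depends only on $n,k,\gamma,\Gamma$.

Suppose that $F_s$ is given. Let $\Pi_+,\Pi_-,\Pi_0$ be the orthogonal projections onto its positive subspace, its negative subspace and its kernel. They are fields, since the signature is constant. Put $B_0=\Pi_0B\Pi_0$. For $p\geq1$ define
$$
Y=\Bigl(\beta\Pi_0-B_0-\frac{\trace(\beta\Pi_0-B_0)}{q}\,\Pi_-\Bigr)+\beta\Bigl(\frac zp\,\Pi_+-\Pi_0\Bigr)+\beta\,(q\Pi_+-p\Pi_-),
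$$
and for $p=0$ define
$$
Y=-B_0+\frac{\trace B_0}{q}\,\Pi_-.
$$
At a given point, choose an orthonormal eigenbasis of $F_s$ that also diagonalizes $B_0$. Then $Y$ has the form (\ref{cone}), with $0\leq c_{ab}\leq2\beta$. Indeed, for $p\geq1$ the three summands use the pairs of eigenvalues with signs $(0,-)$, $(+,0)$ and $(+,-)$, and $\beta\Pi_0-B_0\geq0$. For $p=0$ only the pairs $(0,-)$ are used, and $-B_0\geq0$. In both cases $\trace Y=0$ and
$$
\Pi_0(B+Y)\Pi_0=0,\qquad\Pi_+(B+Y)\Pi_+\geq0,\qquad\Pi_-(B+Y)\Pi_-\leq0 .
$$

Let $\Delta$ be the sum of these three diagonal blocks of $B+Y$. Then $|\Delta|\leq C(n)\beta$ and $\trace\Delta=\trace B$. The field $F_s+\delta\Delta$ has the same positive subspace, negative subspace and kernel as $F_s$, and its nonzero eigenvalues are no closer to zero. The field $F_{s+1}$ will be conjugate to $F_s+\delta\Delta$. Hence, by induction, all the $F_s$ satisfy the eigenvalue bounds in (2) with some $C_0=C_0(n)\geq2$, and $\trace F_N=\trace(F+B)$.

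The operator $B+Y-\Delta$ is the off-diagonal part of $B$. The spectra of the three blocks of $F_s$ are disjoint, and on $\supp\beta$ they are separated by at least $\gamma$. So there is a unique skew-symmetric field $A$ with zero diagonal blocks such that $[A,F_s]=B+Y-\Delta$. It satisfies $|A|\leq C\beta$.

Apply Lemma~\ref{stage} to $F_s$ and $Y$, with $C_0\Gamma$ in place of $\Gamma$ and a small $\eps'$ in place of $\eps$. We obtain $U$ and $h_s$. Put
$$
F_{s+1}=Ue^{\delta A}(F_s+\delta\Delta)e^{-\delta A}U^{-1}.
$$
The field $e^{\delta A}(F_s+\delta\Delta)e^{-\delta A}$ differs from $F_s+\delta(B+Y)$ by at most $C\delta^2$, and $|U-I|\leq C\delta^{1/2}$. Therefore $|F_{s+1}-UF_sU^{-1}-\delta(B+Y)|\leq C\delta^{3/2}$, and Lemma~\ref{stage} gives
$$
\bigl|Ph_s-(F_{s+1}-F_s-\delta B)\bigr|\leq C\delta^{3/2}.
$$

Now put $F'=F_N$ and $h=\sum_{s<N}h_s$. Then
$$
\|h\|_1\leq N\eps',\qquad\|h\|_2\leq CN,\qquad|Ph-(F'-F-B)|\leq CN^{-1/2}.
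$$
By (\ref{E}) and (\ref{lin}), assertion (3) holds if we choose first $N$ large and then $\eps'$ small. Finally, $F_{s+1}$ is joined to $F_s$ by deforming $U$ to $I$ and $\delta$ to $0$ in its definition. This proves (1).
\end{proof}

\section{The case of zero eigenvalues}

In this section $M$ is closed, there is no group and no parameter, and
$$
z\geq1,\qquad q\geq1,\qquad p+q\geq2.
$$
Fix $0<\gamma\leq\Gamma$. We call a constant {\it uniform} if it depends only on $n,\gamma,\Gamma$. The symbol $C_*$ denotes uniform constants, which may change from line to line.

\begin{pred}\label{exact}
There is a uniform $\delta_*>0$ with the following property. Let $F$ be a symmetric field of signature $(p,q,z)$ on $(M,g)$ whose nonzero eigenvalues have absolute values in $[\gamma,\Gamma]$. Suppose that
$$
|\Ric(g)-F+\delta_0I|\leq\delta_0/10\quad\text{for some number }\delta_0\in(0,\delta_*].
$$
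Then there is a smooth $h$ with $\|h\|_2\leq C_*\delta_0^{1/2}$ such that $\Ric(g+h)$ has signature $(p,q,z)$ and is homotopic to $F$ through fields of this signature.
\end{pred}

The proof occupies the rest of the section. Let $V$ be the image and $K$ the kernel of $F$, and let $\Pi_V,\Pi_K$ be the orthogonal projections onto them. For a symmetric operator $R$ close to $F$, consider the Schur complement
$$
\Sch(R)=R_{KK}-R_{KV}R_{VV}^{-1}R_{VK}\in\Sym(K).
$$
The form $R$ is congruent to $R_{VV}\oplus\Sch(R)$. Hence it has signature $(p,q,z)$ exactly when $\Sch(R)=0$. In view of (\ref{E}), put
$$
\Phi(J)=\Sch\bigl(\Ric(g)+\mathcal E(J)\bigr),\qquad\mathcal F(h)=\Phi(Jh).
$$
We have to solve the equation $\mathcal F(h)=0$.

Let $\eta\leq1/10$ be a small uniform constant, to be fixed in Claims~\ref{surj} and~\ref{inv}. We take $\delta_*\leq\eta/2$, so that $|\Ric(g)-F|\leq\eta$. For $|J|\leq3\eta$ the map $\Phi$ is defined, and its first three derivatives in $J$ are bounded by a uniform constant. Put
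$$
s(J,\xi)H=\Phi'(J)(0,0,-\xi\otimes\xi\otimes H),\qquad Q(J)=\tfrac12\Phi''(J).
$$
By the {\it model case} we mean the case where $\Ric(g)=F$ and $J=0$ at the point considered. In this case, for $W=(0,0,-\xi\otimes\xi\otimes H)$ and $T=-\sigma_\xi(H)$, we have
\begin{equation}\label{model}
s(0,\xi)H=T_{KK},\qquad Q(0)(W,W)=-T_{KV}F_{VV}^{-1}T_{VK}.
\end{equation}
We call a vector $\xi\neq0$ {\it good} if $|\Pi_V\xi|\geq|\xi|/2$.

\begin{claim}\label{surj}
If $\eta$ is small enough, then $s=s(J,\xi)$ maps onto $\Sym(K)$ for $|J|\leq3\eta$ and good $\xi$. Its right inverse $s^+=s^*(ss^*)^{-1}$ satisfies $|s^+|\leq C_*|\xi|^{-2}$.
\end{claim}

\begin{proof}
The possible values of $F$ form a compact set of matrices. By homogeneity and continuity, it suffices to prove surjectivity in the model case with $|\xi|=1$. Let $Z\in\Sym(K)$ be orthogonal to the image, and extend $Z$ by zero on $V$. If $H\xi=0$, then $-2\sigma_\xi(H)=H+(\trace H)\,\xi\otimes\xi$. Hence the restriction of the form $Z$ to $\xi^\perp$ equals $-g(Z\xi,\xi)\,g$. Since $\dim V\geq2$, we have $V\cap\xi^\perp\neq0$, so this restriction is zero. Since $\xi\notin K$, the space $V+\xi^\perp$ is the whole tangent space. As $ZV=0$, we get $Z=0$.
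\end{proof}

Next we choose a finite system of phases. At each point, $F$ has a unit eigenvector $v$ with an eigenvalue $-c<0$, and $V$ contains a unit vector orthogonal to $v$. So there is a finite standard refinement $\{\Omega_j,\chi_j\}$ with the following data on each $\Omega_j$: a constant $c_j\in[\gamma,\Gamma]$, a unit section $v_j$ of $V$, an orthonormal frame of $K$, and a function $\varphi_j$, such that
\begin{equation}\label{patch}
|Fv_j+c_jv_j|,\quad\bigl||\nabla\varphi_j|-1\bigr|,\quad|d\varphi_j(v_j)|,\quad|\Pi_K\nabla\varphi_j|\ \leq\ \eta .
\end{equation}
Number by $l=1,\dots,L$ all pairs formed by an index $j$ and a member $u_l$ of the frame of $K$ on $\Omega_j$. From now on we write $\chi_l,c_l,v_l,\varphi_l$ for the corresponding data, and we put $\psi_l=10^l\varphi_l$. Then
$$
\sum_l\chi_l^2\,u_l\otimes u_l=I_K,
$$
and each point lies in at most $z(n+1)$ of the sets $\supp\chi_l$. By (\ref{patch}), the functions $\psi_l$ and $2\psi_l$ have good gradients on $\supp\chi_l$. The same holds for $\psi_l\pm\psi_m$, $l>m$, on $\supp\chi_l\cap\supp\chi_m$. We call all these functions {\it phases}.

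For $a\in\Sym(K)$ and $|J|\leq3\eta$, write $s_l=s(J,\nabla\psi_l)$ and define
\begin{align*}
H_l(a)&=2(2c_l)^{1/2}\chi_l|\nabla\psi_l|^{-2}\,(v_l\otimes au_l+au_l\otimes v_l),\\
W_l^0(a)&=\bigl(0,0,-\nabla\psi_l\otimes\nabla\psi_l\otimes(I-s_l^+s_l)H_l(a)\bigr),\\
\mathcal M_0(J,a)&=\tfrac12\sum_lQ(J)\bigl(W_l^0(a),W_l^0(a)\bigr).
\end{align*}
Note that $|W_l^0(a)|\leq C_*\chi_l|a|$.

\begin{claim}\label{inv}
If $\eta$ is small enough, there is a smooth fiber-preserving map $\Psi(J,f)\in\Sym(K)$, defined for $|J|\leq3\eta$ and $f\in\Sym(K)$ with $|f-I|\leq1/2$, such that $\mathcal M_0(J,\Psi(J,f))=f$ and $|\Psi|\leq2$.
\end{claim}

\begin{proof}
Consider first the model case, with the four quantities in (\ref{patch}) equal to zero. Then $H_l(a)$ is trace-free and annihilates $\nabla\psi_l$. By (\ref{symb}),
$$
-\sigma_{\nabla\psi_l}(H_l(a))=(2c_l)^{1/2}\chi_l\,(v_l\otimes au_l+au_l\otimes v_l).
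$$
By (\ref{model}), $s_lH_l(a)=0$, and the $l$-th term of $\mathcal M_0$ equals $\chi_l^2\,au_l\otimes au_l$. The sum of these terms is $a^2$.

In general, the $l$-th term is $\chi_l^2$ times a quadratic map of $a$ that is unchanged when $\nabla\psi_l$ is rescaled. By compactness, this map tends to $au_l\otimes au_l$ as $\eta\to0$, at a rate depending only on $n,\gamma,\Gamma$. Since $\sum_l\chi_l^2=z$, for small $\eta$ the map $b\mapsto\mathcal M_0(J,b^{1/2})$ is as $C^1$-close to the identity on $\{|b-I|\leq3/4\}$ as we wish. The contraction principle and the implicit function theorem give a smooth inverse $b(J,f)$ for $|f-I|\leq1/2$. Put $\Psi=b^{1/2}$.
\end{proof}

Now $\eta$ and the phases are fixed. We shall use two standard facts on closed manifolds (see \cite[Appendix~A]{Ho}). There are smoothing operators $\mathcal S_\nu$, $\nu\geq1$, such that for all $j\geq0$
\begin{equation}\label{smooth}
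\|\mathcal S_\nu h\|_{j+2}\leq C_j\nu^j\|h\|_2,\qquad\|h-\mathcal S_\nu h\|_2\leq C_j\nu^{-j}\|h\|_{j+2}.
\end{equation}
For integers $i\leq j\leq m$, $i<m$, we have the interpolation inequality
\begin{equation}\label{interp}
\|u\|_j\leq C_m\|u\|_i^{(m-j)/(m-i)}\|u\|_m^{(j-i)/(m-i)}.
\end{equation}
The constants here depend on $(M,g)$.

The next claim is one step of the iteration. It is essential that $\delta_*$ and $C_*$ do not depend on $N$.

\begin{claim}\label{step}
There are uniform constants $\delta_*,C_*$, and constants $A_N\geq1$, $N=1,2,\dots$, depending also on $g$, $F$ and the above choices, with the following property. Let $0<\delta\leq\delta_*$ and $\mu\geq1$, and let $h$ be smooth with
$$
\|h\|_2\leq\eta,\qquad|\mathcal F(h)+\delta I|\leq\delta/5,\qquad\|h\|_{j+2}\leq\mu^j\quad(1\leq j\leq N).
$$
Put $\hat\delta=\delta^{4/3}$ and $\hat\mu=A_N\,\mu\,\delta^{-4/N}$. Then there is a smooth $\hat h$ with
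$$
\|\hat h-h\|_2\leq C_*\delta^{1/2},\quad|\mathcal F(\hat h)+\hat\delta I|\leq\hat\delta/5,\quad\|\hat h\|_{j+2}\leq\hat\mu^j\quad(1\leq j\leq N+1).
$$
\end{claim}

\begin{proof}
The constants $C,C_j,A',A''$ below may depend on $N$, $g$, $F$ and the fixed choices. They do not depend on $h,\delta,\mu$ or on the parameter $\tau$ introduced in Step~2.

{\it Step 1: smoothing.} Put $\nu_0=A'\mu\delta^{-2/N}$ and $\tilde h=\mathcal S_{\nu_0}h$. By (\ref{smooth}), we can choose $A'\geq1$ so that $\|h-\tilde h\|_2\leq\delta^2$. For small $\delta_*$ this gives $\|\tilde h\|_2\leq2\eta$ and $|\mathcal F(\tilde h)+\delta I|\leq\delta/4$. Also $\|J\tilde h\|_j\leq C_j\nu_0^j$, so the chain rule gives $\|\mathcal F(\tilde h)\|_j\leq C_j\nu_0^j$. Hence
$$
\|\mathcal F(\tilde h)\|_j\leq C_j\delta^{1-j/N}\nu_0^j\quad\text{for all }j\geq0.
$$
For $j\leq N$ this follows from (\ref{interp}), and for $j>N$ it is immediate.

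Put $\nu=\nu_0\delta^{-1/N}$. {\it We write $u=O(b)$ if $\|u\|_j\leq C_j\,b\,\nu^j$ for all $j\geq0$.} Thus $J\tilde h=O(1)$, and the field
$$
f=-\delta^{-1}\bigl(\mathcal F(\tilde h)+\hat\delta I\bigr)
$$
satisfies $f=O(1)$ and $|f-I|\leq1/3$ for small $\delta_*$. We have $O(b)\,O(b')=O(bb')$. A fixed smooth fiber-preserving map, defined on a bundle of compact convex sets, takes $O(1)$ to $O(1)$. If two such arguments differ by $O(b)$, so do the values. From now on, $s,s^+,Q,W_l^0,\mathcal M_0,\Psi$ are evaluated at $J=J\tilde h$, so their coefficients are $O(1)$.

Put $\mathcal Lw=\Phi'(J\tilde h)Jw$. For $|Jw|\leq\eta$, Taylor's formula gives
\begin{equation}\label{taylor}
\bigl|\mathcal F(\tilde h+w)-\mathcal F(\tilde h)-\mathcal Lw-Q(Jw,Jw)\bigr|\leq C_*|Jw|^3.
\end{equation}
We extend linear and bilinear maps to complex arguments.

{\it Step 2: approximate inverses.} Let $\tau\in(0,1]$ and $\lambda=\nu/\tau$. Call a linear differential operator {\it small} if it takes $O(b)$ to $O(\tau b)$. Let $\psi$ be a phase, and consider amplitudes $H$ supported in the compact set associated with $\psi$ above. Define $J_\psi$ and $\mathcal L_\psi$ by
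$$
J(\lambda^{-2}e^{\ii\lambda\psi}H)=e^{\ii\lambda\psi}J_\psi H,\qquad\mathcal L(\lambda^{-2}e^{\ii\lambda\psi}H)=e^{\ii\lambda\psi}\mathcal L_\psi H.
$$
By the Leibniz rule, $J_\psi$ differs from $H\mapsto(0,0,-\nabla\psi\otimes\nabla\psi\otimes H)$ by a small operator. Hence $\mathcal L_\psi=s+\mathcal N$, where $s=s(J\tilde h,\nabla\psi)$ and $\mathcal N$ is small. Put
$$
\mathcal G_\psi=s^+\sum_{r=0}^{N-1}(-\mathcal Ns^+)^r.
$$
This operator differs from $s^+$ by a small operator, and it does not enlarge supports. Moreover,
\begin{equation}\label{param}
\mathcal L_\psi\mathcal G_\psi=I-(-\mathcal Ns^+)^N,
\end{equation}
and the last term takes $O(b)$ to $O(\tau^Nb)$.

{\it Step 3: the main waves.} For a section $a=O(1)$ of $\Sym(K)$ put
$$
\widetilde H_l=(I-\mathcal G_{\psi_l}\mathcal L_{\psi_l})H_l(a),\qquad w_1=\delta^{1/2}\lambda^{-2}\sum_l\re\bigl(e^{\ii\lambda\psi_l}\widetilde H_l\bigr).
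$$
By (\ref{param}), $\mathcal L_{\psi_l}\widetilde H_l=O(\tau^N)$. Therefore
\begin{equation}\label{w1}
|\mathcal Lw_1|\leq C\delta^{1/2}\tau^N.
\end{equation}
Let $W_l=J_{\psi_l}\widetilde H_l$. It differs from $W_l^0(a)$ by a small operator applied to $a$, and $Jw_1=\delta^{1/2}\sum_l\re(e^{\ii\lambda\psi_l}W_l)$. Expanding the product, we get
\begin{equation}\label{quad}
Q(Jw_1,Jw_1)=\delta\,\mathcal M(a)+\delta\sum_\psi\re\bigl(e^{\ii\lambda\psi}Z_\psi\bigr),\quad\mathcal M(a)=\tfrac12\sum_lQ(W_l,\overline{W_l}).
\end{equation}
Here $\psi$ runs over the phases $2\psi_l$, $\psi_l+\psi_m$ and $\psi_l-\psi_m$, $l>m$. The coefficient $Z_\psi=O(1)$ equals $\frac12Q(W_l,W_l)$, $Q(W_l,W_m)$ and $Q(W_l,\overline{W_m})$ respectively. The term $\mathcal M(a)$ is real.

{\it Step 4: the amplitude.} Put $\mathcal M_1=\mathcal M-\mathcal M_0$. If $a,a'=O(1)$ and $a-a'=O(b)$, then bilinearity gives
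$$
\mathcal M_1(a)=O(\tau),\qquad\mathcal M_1(a)-\mathcal M_1(a')=O(\tau b).
$$
Define $a_0=\Psi(f)$ and $a_{r+1}=\Psi(f-\mathcal M_1(a_r))$ for $0\leq r<N$. Since $|f-I|\leq1/3$, all the arguments lie in the domain of $\Psi$ when $\tau\leq1/C$. By induction, $a_r=O(1)$ and $a_{r+1}-a_r=O(\tau^{r+1})$. We take $a=a_N$ in Step~3. Then $|a|\leq2$ and
\begin{equation}\label{mean}
\mathcal M(a)-f=\mathcal M_1(a_N)-\mathcal M_1(a_{N-1})=O(\tau^N).
\end{equation}

{\it Step 5: the correction.} Put
$$
w_2=-\delta\lambda^{-2}\sum_\psi\re\bigl(e^{\ii\lambda\psi}\mathcal G_\psi Z_\psi\bigr),\qquad\hat h=\tilde h+w_1+w_2,
$$
with the same range of $\psi$ as in (\ref{quad}). By (\ref{param}), (\ref{quad}) and (\ref{mean}),
\begin{equation}\label{w2}
|\mathcal Lw_2+Q(Jw_1,Jw_1)-\delta f|\leq C\delta\tau^N.
\end{equation}
At each point the number of nonzero terms in $w_1$ and $w_2$ is bounded by a uniform constant. Moreover, $|W_l^0(a)|\leq C_*$ and $|\nabla\psi|^2|s^+|\leq C_*$. Hence
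\begin{equation}\label{size}
|Jw_1|\leq(C_*+C\tau)\,\delta^{1/2},\qquad|Jw_2|\leq(C_*+C\tau)\,\delta .
\end{equation}

Now choose $\tau=\delta^{1/N}/A''$, where $A''$ is so large that Step~4 applies, $C\tau\leq1$ in (\ref{size}), and $C\tau^N\leq\delta$ in (\ref{w1}) and (\ref{w2}). Then $\|\hat h-h\|_2\leq C_*\delta^{1/2}$. For small $\delta_*$ we may apply (\ref{taylor}) to $w=w_1+w_2$. Since $\mathcal F(\tilde h)+\delta f=-\hat\delta I$, we obtain
$$
|\mathcal F(\hat h)+\hat\delta I|\leq C_*\delta^{3/2}\leq\hat\delta/5,
$$
again for a small uniform $\delta_*$. Finally, $\|\hat h\|_{j+2}\leq C_j\lambda^j$ for all $j$, and $\lambda=A'A''\mu\delta^{-4/N}$. This gives the last estimate of the claim for a suitable $A_N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exact}]
For small $\delta_*$ we have $|\mathcal F(0)+\delta_0I|\leq\delta_0/10+C_*\delta_0^2\leq\delta_0/5$. Start with $h_0=0$ and $\mu_0=N_0=1$. Apply Claim~\ref{step} to $(h_m,\delta_m,\mu_m,N_m)$ to get $h_{m+1},\delta_{m+1},\mu_{m+1}$. Put $N_{m+1}=N_m+1$ if $\log A_{N_m+1}\leq m$, and $N_{m+1}=N_m$ otherwise. Since $\delta_{m+1}=\delta_m^{4/3}$, for small $\delta_*$ we have
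$$
\|h_m\|_2\leq C_*\sum_r\delta_r^{1/2}\leq2C_*\delta_0^{1/2}\leq\eta .
$$
So the process never stops.

By construction, $N_m\to\infty$ and $\log A_{N_m}\leq\max(m,\log A_1)$. The numbers $\log\delta_m^{-1}=(4/3)^m\log\delta_0^{-1}$ grow geometrically. Hence
$$
\log\mu_{m+1}=\sum_{r\leq m}\Bigl(\log A_{N_r}+\frac4{N_r}\log\delta_r^{-1}\Bigr)=o(\log\delta_m^{-1}).
$$
Fix $j\geq1$. As soon as $N_m\geq2j$, interpolation between $\|\cdot\|_2$ and $\|\cdot\|_{2j+2}$ gives
$$
\|h_{m+1}-h_m\|_{j+2}\leq C_j\,\delta_m^{1/4}\mu_{m+1}^j=\delta_m^{1/4-o(1)}.
$$
Therefore $h_m$ converges in $C^\infty$ to a smooth $h$ with $\mathcal F(h)=0$ and $\|h\|_2\leq C_*\delta_0^{1/2}$.

An operator $R$ with $\Sch(R)=0$ is determined by the pair $(R_{VV},R_{VK})$. For $R=\Ric(g+h)$, the segment from this pair to $(F_{VV},0)$ gives the required homotopy.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
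If (1) holds, then the positive subspaces, the negative subspaces and the kernels of the Ricci operator form the subbundles in (2). Conversely, (2) gives a symmetric $2$-tensor field of signature $(p,q,z)$. For $p=0$, a metric $g_0$ with $\Ric(g_0)<0$ exists by \cite{Lo}. So it suffices to prove the last two sentences of the theorem.

We use $g_0$ as the background metric. If $p\geq1$, put $\gamma=1$. If $p=0$, choose $\gamma>0$ with $\Ric(g_0)\leq-2\gamma I$. The given field is homotopic to $F=\gamma(\Pi_+-\Pi_-)$, where $\Pi_\pm$ are the projections onto its positive and negative subspaces. For $0<\delta\leq\gamma/2$ put
$$
B=\Ric(g_0)-F+\delta I,\qquad\beta=\Gamma=\|\Ric(g_0)\|_0+2\gamma .
$$
Then $|B|\leq\beta$, and $B\leq0$ if $p=0$. Proposition~\ref{absorb} gives a field $F'$ and a metric $g$ such that
$$
\|g-g_0\|_1\leq\eps,\qquad|\Ric(g)-F'+\delta I|\leq\eps,\qquad\trace F'=\trace\Ric(g_0)+n\delta.
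$$
The field $F'$ is homotopic to $F$. Its nonzero eigenvalues have absolute values in $[\gamma,C_0\Gamma]$, and this interval does not depend on $\delta$ or $\eps$.

If $z=0$, take $\eps<\delta$. Then the segment from $F'$ to $\Ric(g)$ consists of nondegenerate forms, and $g$ is the required metric when $\delta$ is small.

If $z\geq1$, regard $F'$ as a bilinear form and pass to the background metric $g$. For $\eps$ small compared with $\delta$, the nonzero eigenvalues of $F'$ with respect to $g$ have absolute values in $[\gamma/2,2C_0\Gamma]$, and $|\Ric(g)-F'+\delta g|\leq\delta/10$. Take $\delta$ smaller than the constant $\delta_*$ of Proposition~\ref{exact} for this interval. We obtain a metric $g+h$ whose Ricci tensor has signature $(p,q,z)$ and is homotopic to $F'$, with $\|h\|_2\leq C_*\delta^{1/2}$ relative to $g$. As $\delta\to0$, these metrics converge to $g_0$ in $C^1$. By (\ref{E}) and the formula for $\trace F'$, their scalar curvatures converge uniformly to that of $g_0$.
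\end{proof}

\begin{proof}[Proof of Theorem~\ref{hprin}]
Let $k\geq0$. Consider continuous maps $g:\partial D^k\to\mathcal R^G_{p,q}$ and $F:D^k\to\mathcal T^G_{p,q}$ with $F=\Ric(g)$ on $\partial D^k$. By the usual criterion for weak equivalences, it suffices to extend $g$ to a map $g':D^k\to\mathcal R^G_{p,q}$ such that $\Ric(g')$ is homotopic to $F$ relative to $\partial D^k$.

Invariant metrics form a convex set, so $g$ extends to a family $g_0$ of invariant metrics over $D^k$. The bilinear form $B=\Ric(g_0)-F$ vanishes for $t\in\partial D^k$. Let $\rho_1,\rho_2,\dots$ be a locally finite partition of unity on $M/G$ with compact supports. Starting from $g_0$ and $F_0=F$, we construct families of metrics $g_i$ and of forms $F_i\in\mathcal T^G_{p,q}$ such that
\begin{equation}\label{rest}
\Ric(g_i)=F_i+\sum_{j>i}\rho_jB .
\end{equation}
Apply Proposition~\ref{absorb} with the background metric $g_{i-1}$ to the fields $F_{i-1}$ and $\rho_iB$ and the function
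$$
\beta(x,t)=\rho_i(x)\max_{y\in\supp\rho_i}|B(y,t)|.
$$
Suitable $\gamma$ and $\Gamma$ exist by compactness. Put $g_i=g_{i-1}+h$, and define $F_i$ by (\ref{rest}). Then $|F_i-F'|\leq\eps$, and $F_i=F'=F_{i-1}$ on $\{\beta=0\}$. For $\eps<\gamma$, the segment from $F'$ to $F_i$ consists of nondegenerate forms. Thus $F_i$ is homotopic to $F_{i-1}$ in $\mathcal T^G_{p,q}$. Nothing changes for $t\in\partial D^k$ or outside $\supp\rho_i$.

Over each compact subset of $M/G$ only finitely many steps are nontrivial. Hence $g_i$ stabilizes locally to a family $g'$, and the homotopies can be concatenated to a homotopy from $F$ to $\Ric(g')$. This proves the first assertion.

For the second, take $k=0$ and let $g_0$ be the given metric. Each $h$ has compact support and is as $C^1$-small as we wish, which gives the required estimate. If $|g'-g_0|\leq1/2$ and $g_0$ is complete, then so is $g'$.
\end{proof}

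\begin{proof}[Proof of Corollaries~\ref{c1}--\ref{c3}]
A closed connected manifold has a line field if and only if its Euler characteristic is zero. Every finitely presented group is the fundamental group of a closed five-manifold, and such a manifold has zero Euler characteristic. This gives Corollary~\ref{c1}. Closed orientable three-manifolds are parallelizable, which gives Corollary~\ref{c2}.

The quotient in Corollary~\ref{c3}(1) is parallelizable, so Theorem~\ref{main} applies to it. It is also aspherical, so any metric on it with $q=0$ is flat by \cite{CG}. For (2), note that $G\times T^3$ has a $G$-invariant frame and a complete $G$-invariant product metric, and apply Theorem~\ref{hprin}.
\end{proof}

\begin{remark}
The condition $\dim(M/G)\geq3$ in Theorem~\ref{hprin} cannot be dropped. For $\dim(M/G)=0$ this follows from \cite{Nik}. For $\dim(M/G)=1$, let $G=T^{n-1}$ act on $T^n$. An invariant metric is locally of the form $dt^2+g_t$ with flat $g_t$, and $\partial_t$ is an eigenvector of its Ricci operator. Let $\rho(t)$ be the volume of the orbits and $A$ their shape operator. The eigenvalue of $\partial_t$ is $-(\rho'/\rho)'-\trace A^2$, which is nonpositive somewhere. The other eigenvalues have sum $-\rho''/\rho$. So the signature $(n-1,1,0)$ would force $\rho''<0$ everywhere on a circle, which is impossible. We do not know what happens for $\dim(M/G)=2$.
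\end{remark}

\end{document}
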